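\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\T{\mathbb T}
\def\1{{\bf 1}}
\def\OO{{\cal O}}
\def\DD{{\cal D}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spec}{spec}

\begin{document}
\title{Dynamical Localization for the Quantum Kicked Rotor with Arbitrary Kick Strength}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the quantum kicked rotor $U=e^{-i(TN^2+bN)}e^{-iV(x)}$, $N=-i\,d/dx$, on the circle. The kick $V$ is real-analytic and may be arbitrarily large, for example $V=\kappa\cos x$ with any $\kappa$. We prove that, for all $T$ outside a set of Hausdorff dimension zero, the spectrum of $U$ is pure point, the eigenfunctions decay exponentially in momentum, and all Sobolev norms stay bounded in time. Localization was previously known for small kicks. The proof takes place in the space of momenta. It rests on Jensen's inequality for a determinant which is analytic in the quasi-momentum.
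\end{abstract}

\tableofcontents

\section{Introduction}

The quantum kicked rotor is the unitary operator
\begin{equation}\label{U}
U=e^{-i(TN^2+bN)}e^{-iV(x)},\qquad N=-i\frac{d}{dx},
\end{equation}
in $L_2(\R/2\pi\Z)$, where $V$ is a real-valued analytic function and $T,b\in\R$. It describes one period of the motion of a rotor which is kicked at equal time intervals. The parameter $T$ is proportional to the time between kicks, and $b$ plays the role of a quasi-momentum. The standard model is $V=\kappa\cos x$, $b=0$.

The classical counterpart of \eqref{U} is the Chirikov standard map, whose energy is observed to grow diffusively when the kicks are strong. Casati, Chirikov, Izrailev and Ford \cite{CCIF} found numerically that the quantum energy stops growing. Fishman, Grempel and Prange \cite{FGP} explained this as Anderson localization in the lattice of momenta, with the phases $Tn^2$ in place of a random potential. The effect has been seen in experiments with cold atoms \cite{MR}. The resulting conjecture is that, for every $\kappa$ and almost every $T$, the spectrum of $U$ is pure point and the energy is bounded. Some values of $T$ must be excluded. Rational $T/\pi$ leads to quantum resonance \cite{IS}, and continuous spectrum also occurs for some Liouville $T/\pi$ \cite{CG}.

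The closest rigorous result is due to Bourgain \cite{Bo}, see also \cite{Bo2}. He proved localization for small $\kappa$ and for parameters outside a set of small measure. Small hopping is also assumed in \cite{SY}, where the tangent form of the model is treated. For CMV matrices generated by the skew-shift, which are related models with a single channel of propagation, smallness is not needed \cite{Kr,CW}. These proofs use $2\times2$ transfer matrices, which \eqref{U} does not have. When the forcing is smooth in time, transitions between high momenta are weak, and KAM or adiabatic methods apply \cite{Be,Ho}. Kicks give no such gain, since the matrix of $e^{-iV}$ is the same at all momenta. We know of no earlier proof of localization for a large $\kappa$ and a set of $T$ of positive measure.

Here we prove the conjecture. Let $\delta_n=(2\pi)^{-1/2}e^{inx}$. We call $T$ \emph{Diophantine} if there are $c>0$ and an integer $\nu\ge1$ such that
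\begin{equation}\label{dioph}
|\sin (hT)|\ge c\,h^{-\nu},\qquad h=1,2,\dots
\end{equation}
Fix a real-analytic $V$. The statements below hold in each of two cases:
\begin{itemize}
\item[(a)] $b$ is arbitrary, and $T$ lies outside a set of Hausdorff dimension zero;
\item[(b)] $T$ is any Diophantine number, and $b$ lies outside a set of Hausdorff dimension zero.
\end{itemize}
\begin{enumerate}
\item There are $\gamma=\gamma(V)>0$ and $C=C(V,T,b)$ such that
\begin{equation}\label{main}
|\langle\delta_n,f(U)\delta_m\rangle|\le Ce^{-\gamma|n|}\qquad\text{when } |n|\ge4|m|,
\end{equation}
for every Borel function $f$ with $|f|\le1$. In particular, this applies to all powers $U^t$, $t\in\Z$.

\item The operator $U$ has an orthonormal basis of eigenfunctions $\psi_j$ with $|\langle\delta_n,\psi_j\rangle|\le C_je^{-\gamma|n|}$. Thus, the localization length is bounded independently of $T$ and $b$.

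\item For every $s\in\R$,
\begin{equation}\label{sob}
\sup_{t\in\Z}\|U^t\|_{H^s\to H^s}<\infty .
\end{equation}
In particular, the kinetic energy remains bounded whenever it is initially finite.
\end{enumerate}
Our proof gives no explicit value of $\gamma$. It does not address the prediction that the localization length is of order $\kappa^2$.

Our argument has parallels with the momentum space analysis of quasi-periodic Schr\"odinger operators by Karpeshina and Shterenberg \cite{KS}. They compare a central box of the momentum lattice with distant boxes. Resonances are described as zeros of determinants of boxes. These determinants are continued to complex values of a parameter of the momentum and are controlled by the theory of analytic functions. The resolvent of a box is then estimated through the distance to its poles, and a small set of parameters is deleted. In \cite{KS} the high energy provides a region where the determinants are understood. The kicked rotor has no small parameter. Our main observation is that such a region exists nevertheless: when the quasi-momentum tends to imaginary infinity, a suitable determinant becomes a power of a Toeplitz determinant.

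Here is an outline. Let $P$ be the projection onto the momenta $n\le0$. We regard $\det(PU^tP)$, after a cut-off, as an analytic function of $e^{-ib}$ in the unit disc. Jensen's inequality and the strong Szeg\H o theorem show that $-\log|\det(PU^tP)|$ is $O(t)$ on average over $b$. If a positive fraction of states had a positive velocity, they would cross the origin with probability tending to one. Then the same quantity would grow faster than $t$. Hence the asymptotic velocity is zero (Step I). Next, zero velocity means that conjugation of $U$ by $e^{aN}$, with a small $a$, changes determinants very little. This gives exponential decay for the cofactors of a box (Step II). For Diophantine $T$, the determinant of a box is small only near its zeros. Cramer's rule then gives exponential decay of the resolvent away from its poles (Step III). Finally, the eigenvalues of the central box and of a distant box move with different speeds as $T$ or $b$ varies, so resonances between them are rare. No iteration over scales is needed.

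Several ideas are borrowed. Evaluating a subharmonic function at the centre of the disc is Herman's method \cite{He}. The combination of a uniform upper bound for minors, a lower bound for the determinant, and elimination of double resonances follows Bourgain and Goldstein \cite{BG}. The asymptotic velocity is used as in \cite{AK}, and the conjugation by $e^{aN}$ as in \cite{CT,HN}. Step II is a finite-dimensional form of inequalities for the Fuglede--Kadison determinant \cite{FK,Br}. It plays the role which Kotani theory \cite{KoS} has for operators on a strip.

Section 2 contains notation and the quoted theorems. Sections 3--5 are Steps I--III. The resonant set is constructed in Section 6, and results 1--3 are proved in Section 7. Two auxiliary lemmas are proved in Section 8, and Section 9 lists the notation.

\section{Preliminary Remarks}

We use the basis $\delta_n$ to identify the Hilbert space with $\ell^2(\Z)$, and write $A(n,m)=\langle\delta_n,A\delta_m\rangle$. Then $N\delta_n=n\delta_n$ and $V=\sum_kV_kS^k$, where $S\delta_n=\delta_{n+1}$. Fix $\rho>0$ such that
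$$
K:=\sum_k(1+|k|)\,|V_k|\,e^{\rho|k|}<\infty .
$$
For $y\in\T=\R/2\pi\Z$ put
$$
W=e^{-iV},\qquad D_y=e^{-i(TN^2+yN)},\qquad U_y=D_yW,
$$
so that $U=U_b$. Integrals over $y\in\T$ and over $|w|=1$ are taken with respect to normalized measure. By $\|\cdot\|_1$ and $\|\cdot\|_2$ we denote the trace and Hilbert--Schmidt norms. Singular values $s_i(A)$ are listed in decreasing order, and $\adj A$ is the adjugate matrix, $A\adj A=\det A$.

Since $W$ commutes with $S$,
\begin{equation}\label{cov}
S^{-j}U_yS^j=e^{-i(Tj^2+yj)}\,U_{y+2Tj}.
\end{equation}
Let $J$ be multiplication by $-V'(x)$. Then $W^{-1}NW=N+J$, and therefore
\begin{equation}\label{heis}
U_y^{-t}NU_y^t=N+\sum_{s=0}^{t-1}U_y^{-s}JU_y^s,\qquad t\ge1.
\end{equation}

A \emph{box} $\Lambda$ is a finite interval of $\Z$. We denote its number of points by $\ell$ and its characteristic projection by $Q$. Put
$$
U_{y,\Lambda}=D_y\,e^{-iQVQ}\quad\text{on }\ell^2(\Lambda).
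$$
This is a unitary matrix. As in \eqref{cov}, $S^{-j}U_{y,\Lambda+j}S^j=e^{-i(Tj^2+yj)}U_{y+2Tj,\Lambda}$. Hence, estimates which are uniform in $y$ and in the spectral parameter need only be proved for $\Lambda=[0,\ell)$. When convenient, operators on $\ell^2(\Lambda)$ are extended by zero to $\ell^2(\Z)$.

Let $\phi$ be a real function on $\Z$ with $|\phi(n)-\phi(m)|\le\rho|n-m|$. By the Schur test, for $A=V$ or $A=QVQ$,
\begin{equation}\label{weight}
\|e^{\phi}Ae^{-\phi}\|\le K,\qquad \|e^{\phi}e^{-isA}e^{-\phi}\|\le e^K,\quad |s|\le1 .
\end{equation}
In particular, $\|e^{\rho|N|}U_y^t\delta_0\|\le e^{Kt}$. We also use Duhamel's formula, valid for any bounded $A$:
\begin{equation}\label{duh}
e^{-iQAQ}Q-Qe^{-iA}=i\int_0^1e^{-isQAQ}\,QA(1-Q)\,e^{-i(1-s)A}\,ds .
\end{equation}

For $|\alpha|\le\rho$ and $|w|=1$ let $V^\alpha=\sum_kV_ke^{\alpha k}S^k=e^{\alpha N}Ve^{-\alpha N}$ and
$$
X_\alpha=wD_ye^{-iV^\alpha},\qquad
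X_{\alpha,\Lambda}=wD_ye^{-iQV^\alpha Q}Q=w\,e^{\alpha N}U_{y,\Lambda}e^{-\alpha N}.
$$
The norms of these operators do not exceed $e^K$.

\begin{lemma}\label{L:bdry}
The norms $\|X_{\alpha,\Lambda}-QX_\alpha\|_1$ and $\|X_{\alpha,\Lambda}^*-QX_\alpha^*\|_1$ do not exceed $Ke^K$.
\end{lemma}
\begin{proof}
The operator $QS^k(1-Q)$ has rank at most $|k|$. Hence $\|QA(1-Q)\|_1\le K$ for $A=V^\alpha$ and for $A=-(V^\alpha)^*$. Apply \eqref{duh}, noting that $D_y$ is unitary and commutes with $Q$.
\end{proof}

Apart from basic spectral theory, we quote three classical results.

1) \emph{The strong Szeg\H o theorem} for complex symbols \cite{Wi}. If $\psi=\sum\psi_ke^{ikx}$ is smooth, then the $m\times m$ Toeplitz determinant with symbol $e^\psi$ equals $\exp\big(m\psi_0+\sum_{k\ge1}k\psi_k\psi_{-k}+o(1)\big)$ as $m\to\infty$. For $\psi=-iV$ its modulus tends to $e^{-\sigma}$, where
\begin{equation}\label{sigma}
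\sigma=\sum_{k\ge1}k|V_k|^2 .
\end{equation}

2) \emph{Unique ergodicity of the skew-shift} \cite{Fu}. If $T/\pi$ is irrational and $F$ is continuous, then, uniformly in $y$ and $w$,
\begin{equation}\label{UE}
\lim_{\ell\to\infty}\frac1\ell\sum_{j=0}^{\ell-1}F\big(y+2Tj,\,we^{-i(Tj^2+yj)}\big)=\iint F\,dy\,dw .
\end{equation}

3) \emph{Van der Corput's inequality} \cite[Ch.~1, Lemma 3.1]{KN}. If $|u_j|\le1$ and $2\le H\le\ell$ is an integer, then
\begin{equation}\label{vdc}
\Big|\sum_{j=0}^{\ell-1}u_j\Big|^2\le\frac{2\ell^2}{H}+4\ell\max_{1\le h<H}\Big|\sum_{j=0}^{\ell-1-h}u_{j+h}\bar u_j\Big| .
\end{equation}

\section{Step I. Absence of Ballistic Motion}

In this section $T$ is an arbitrary real number.

\subsection{A Determinant Analytic in the Quasi-momentum}

Let $P$ be the projection onto $n\le0$, and $P_M$ the projection onto $-2M\le n\le0$. Put
$$
g_M(n)=|n+M|-M,\qquad U_y^{(M)}=e^{-iyg_M(N)}\,e^{-iTN^2}W .
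$$
Note that $g_M(n)=n$ for $n\ge-M$. Hence $U_y^{(M)}\to U_y$ and $P_M\to P$ strongly as $M\to\infty$. The determinants below are taken on the range of $P_M$.

\begin{lemma}\label{L:jensen}
For all positive integers $M$ and $t$,
\begin{equation}\label{jensen}
\int\log\big|\det\big(P_M(U_y^{(M)})^tP_M\big)\big|\,dy\ \ge\ t\log|\det(P_MWP_M)| .
\end{equation}
\end{lemma}

\begin{corollary}\label{C:jensen}
Let $\varphi_i(y)\in\ell^2(\Z)$ be finitely many measurable vector functions such that $\sum_i|\varphi_i(y)\rangle\langle\varphi_i(y)|\le1$ for almost every $y$. Then, for all $t\ge1$ and $\mu>0$,
\begin{equation}\label{trial}
\int\sum_i\Big(\mu\|P\varphi_i\|^2-e^\mu\|PU_y^tP\varphi_i\|^2\Big)\,dy\le2\sigma t .
\end{equation}
\end{corollary}

\begin{proof}[Proof of the lemma]
Let $m=2M+1$. We work in the exterior power $\wedge^m\ell^2(\Z)$, with the orthonormal basis $\delta_{n_1}\wedge\dots\wedge\delta_{n_m}$, $n_1<\dots<n_m$. Put $\Omega=\delta_{-2M}\wedge\dots\wedge\delta_0$. For any bounded $A$ we have $\langle\Omega,(\wedge^mA)\Omega\rangle=\det(P_MAP_M)$.

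Let ${\cal L}$ be the diagonal operator which multiplies $\delta_{n_1}\wedge\dots\wedge\delta_{n_m}$ by
$$
\sum_{i=1}^mg_M(n_i)-\sum_{n=-2M}^0g_M(n).
$$
We have $g_M\le0$ on $[-2M,0]$ and $g_M\ge1$ elsewhere. Therefore, the eigenvalues of ${\cal L}$ are nonnegative integers, and its kernel is spanned by $\Omega$. For $|q|\le1$ the operator $q^{\cal L}$ is a contraction. It is strongly continuous in the closed disc and holomorphic inside. At $q=0$ it is the projection onto $\Omega$.

Let $B=\wedge^m(e^{-iTN^2}W)$. The function
$$
F(q)=\langle\Omega,(q^{\cal L}B)^t\,\Omega\rangle
$$
is continuous in the closed disc and holomorphic inside. At the centre,
$$
|F(0)|=|\langle\Omega,B\Omega\rangle|^t=|\det(P_MWP_M)|^t .
$$
For $q=e^{-iy}$ the operator $q^{\cal L}B$ equals $\wedge^mU_y^{(M)}$ up to a scalar factor of modulus one. Hence $|F(e^{-iy})|$ is the modulus of the determinant on the left of \eqref{jensen}. Thus, \eqref{jensen} is Jensen's inequality for $F$.
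\end{proof}

\begin{proof}[Proof of the corollary]
Let $A=P_M(U_y^{(M)})^tP_M$, $Y=A^*A$ and $R=\sum_i|P_M\varphi_i\rangle\langle P_M\varphi_i|$. On the range of $P_M$ we have $0\le Y\le1$ and $0\le R\le1$. Since $-\log u\ge\mu-e^\mu u$ for $u>0$, for invertible $Y$ we get
$$
-2\log|\det A|=\Tr(-\log Y)\ge\Tr\big(R(-\log Y)\big)\ge\mu\Tr R-e^\mu\Tr(RY).
$$
The resulting inequality is trivial when $Y$ is not invertible. Its right-hand side equals $\sum_i(\mu\|P_M\varphi_i\|^2-e^\mu\|A\varphi_i\|^2)$. We integrate over $y$, use \eqref{jensen}, and let $M\to\infty$. Dominated convergence and the Szeg\H o theorem give \eqref{trial}.
\end{proof}

\subsection{The Asymptotic Velocity}

Let ${\cal H}=L_2(\T;\ell^2(\Z))$, and let $e_n\in{\cal H}$ be the constant function $\delta_n$. Families of operators depending on $y$ act in ${\cal H}$ fibrewise. We introduce the unitary operator $({\cal S}\Psi)(y)=S\Psi(y+2T)$. It satisfies ${\cal S}^ne_0=e_n$ and ${\cal S}^{-n}N{\cal S}^n=N+n$. Put
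$$
v_t=\frac1t\sum_{s=0}^{t-1}U_y^{-s}JU_y^s,\qquad N(t)=U_y^{-t}NU_y^t=N+tv_t .
$$
The scalar factors in \eqref{cov} cancel in $v_t$, so $v_t$ commutes with ${\cal S}$. Hence ${\cal S}^{-n}N(t){\cal S}^n=N(t)+n$.

\begin{lemma}\label{L:vel}
The operators $v_t$ converge strongly in ${\cal H}$ to a bounded self-adjoint operator $v$. It commutes with ${\cal S}$ and with multiplication by bounded functions of $y$, and $\langle e_0,ve_0\rangle=0$. Moreover, $f(N(t)/t)\to f(v)$ strongly for every bounded continuous $f$.
\end{lemma}

This follows from the mean ergodic theorem, see Appendix 1.

\begin{theorem}\label{T:zero}
For every real $T$,
\begin{equation}\label{zero}
\lim_{t\to\infty}\frac1{t^2}\int\|NU_y^t\delta_0\|^2\,dy=0 .
\end{equation}
\end{theorem}

\begin{corollary}\label{C:zero}
There is $t_*=t_*(V)$ such that for every $T$ one can find an integer $t_0$, $1\le t_0\le t_*$, with
\begin{equation}\label{t0}
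\Big(\int\|NU_y^{t_0}\delta_0\|^2\,dy\Big)^{1/2}<\frac{t_0}{100}.
\end{equation}
\end{corollary}

Indeed, by \eqref{heis} the left-hand side of \eqref{t0} is a continuous periodic function of $T$. By the theorem, the open sets of $T$ defined by \eqref{t0} for $t_0=1,2,\dots$ cover the circle. It remains to choose a finite subcover.

\begin{proof}[Proof of the theorem]
The expression under the limit in \eqref{zero} is $\|v_te_0\|^2$. So we have to prove that $ve_0=0$.

Fix $c>0$ and put $\Pi=\1_{[2c,\infty)}(v)$, $p=\|\Pi e_0\|^2$. The projection $\Pi$ commutes with ${\cal S}$ and with functions of $y$. In particular, it acts fibrewise by orthogonal projections $\Pi_y$. We apply Corollary \ref{C:jensen} to the vectors
$$
\varphi_n(y)=\Pi_y\delta_n,\qquad -ct\le n\le0 .
$$
They are admissible, since $\sum_n|\varphi_n\rangle\langle\varphi_n|=\Pi_yQ\Pi_y$ for a projection $Q$. All norms below are in ${\cal H}$.

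First, conjugation by ${\cal S}^n$ gives
\begin{equation}\label{tail}
\|(1-P)\Pi e_n\|=\|\1_{(-n,\infty)}(N)\,\Pi e_0\|\to0\quad\text{as }n\to-\infty .
\end{equation}
Since $\|\Pi e_n\|^2=p$, it follows that
\begin{equation}\label{first}
\sum_{-ct\le n\le0}\|P\Pi e_n\|^2=cpt+o(t).
\end{equation}

Second, let $f$ be continuous, $0\le f\le1$, with $f=1$ on $(-\infty,c]$ and $f=0$ on $[2c,\infty)$. For $-ct\le n\le0$,
$$
\|PU_y^t\Pi e_n\|=\|\1_{(-\infty,0]}(N(t))\,\Pi e_n\|
=\|\1_{(-\infty,-n]}(N(t))\,\Pi e_0\|\le\|f(N(t)/t)\,\Pi e_0\| .
$$
The right-hand side does not depend on $n$. By Lemma \ref{L:vel}, it tends to $\|f(v)\Pi e_0\|=0$. Together with \eqref{tail}, this gives
\begin{equation}\label{second}
\sum_{-ct\le n\le0}\|PU_y^tP\,\Pi e_n\|^2=o(t).
\end{equation}

We substitute \eqref{first} and \eqref{second} into \eqref{trial}, divide by $t$, and let $t\to\infty$ with $\mu$ fixed. The result is $\mu cp\le2\sigma$. Since $\mu$ is arbitrary, $p=0$. Since $c$ is arbitrary, the spectral measure of $v$ at the vector $e_0$ is supported in $(-\infty,0]$. Its mean is $\langle e_0,ve_0\rangle=0$. Therefore it is concentrated at zero, that is, $ve_0=0$.
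\end{proof}

\section{Step II. Estimates for the Cofactors of a Box}

In this section $T/\pi$ is irrational.

\subsection{Traces and Regularized Determinants}

\begin{lemma}\label{L:trace}
Let $Z$ be a fixed polynomial in the operators $X_\alpha$, $X_\alpha^*$, $X_0$, $X_0^*$. Let $Z_\Lambda$ be the same polynomial in the matrices $X_{\alpha,\Lambda}$, $X_{\alpha,\Lambda}^*$, $X_{0,\Lambda}$, $X_{0,\Lambda}^*$, where $\Lambda=[0,\ell)$. Then, uniformly in $y$ and $w$,
$$
\lim_{\ell\to\infty}\frac1\ell\Tr Z_\Lambda=\iint Z(0,0)\,dy\,dw .
$$
\end{lemma}
\begin{proof}
Applying Lemma \ref{L:bdry} to one factor at a time, we obtain $\|Z_\Lambda-QZ\|_1=O(1)$, uniformly in $y$, $w$ and $\ell$. The function $F(y,w)=Z(0,0)$ is continuous, since the operators involved are bounded and strongly continuous in $(y,w)$. As $V^\alpha$ commutes with $S$, the computation leading to \eqref{cov} gives
$$
Z(j,j)=F\big(y+2Tj,\,we^{-i(Tj^2+yj)}\big).
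$$
It remains to use \eqref{UE}.
\end{proof}

For an $\ell\times\ell$ matrix $A$ and $\eta>0$ put
$$
\DD_\eta(A)=\prod_{i=1}^\ell\big(s_i(A)+\eta\big).
$$
The singular value decomposition shows that
\begin{equation}\label{adj}
\|\adj A\|=\prod_{i=1}^{\ell-1}s_i(A)\le\eta^{-1}\DD_\eta(A).
\end{equation}

\begin{corollary}\label{C:trace}
For fixed $\alpha$ and $\eta$, and $\Lambda=[0,\ell)$, the limit
$$
\Phi_\alpha(\eta)=\lim_{\ell\to\infty}\frac1\ell\log\DD_\eta(1-X_{\alpha,\Lambda})
$$
exists uniformly in $y$ and $w$, and does not depend on them.
\end{corollary}
\begin{proof}
We have $\log\DD_\eta(A)=\Tr h(A^*A)$, where $h(u)=\log(\sqrt u+\eta)$. Approximate $h$ by polynomials, uniformly on $[0,(1+e^K)^2]$, and apply the lemma.
\end{proof}

\begin{lemma}\label{L:prod}
For every integer $t\ge1$ there is $\eta=\eta(K,t)>0$ with the following property. If $X$ is an $\ell\times\ell$ matrix, $\|X\|\le e^K$ and $\zeta=e^{2\pi i/t}$, then
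\begin{equation}\label{prod}
\sum_{j=0}^{t-1}\log\DD_\eta(1-\zeta^jX)\le\ell\log3+\sum_{i=1}^\ell\log^+s_i(X^t).
\end{equation}
\end{lemma}

The proof is in Appendix 2. It is essential that $\eta$ does not depend on $\ell$.

\subsection{Exponential Decay of the Cofactors}

\begin{theorem}\label{T:cof}
There is $a=a(V)\in(0,\rho/2]$ with the following property. If $T/\pi$ is irrational and $\ell\ge\ell_0(V,T)$, then
\begin{equation}\label{cof}
\big|\adj(1-wU_{y,\Lambda})(n,m)\big|\le e^{a\ell/20}\,e^{-a|n-m|},\qquad n,m\in\Lambda,
\end{equation}
for every box $\Lambda$ with $\ell$ points, every $y$, and every $w$ with $|w|=1$.
\end{theorem}

\begin{proof}
For $|\alpha|\le\rho/2$ we have $|e^{\alpha n}-1-\alpha n|\le C\alpha^2e^{\rho|n|}$. By \eqref{weight}, there is $C_*=C_*(V)$ such that
$$
\|(e^{\alpha N}-1-\alpha N)U_y^t\delta_0\|\le C_*\alpha^2,\qquad 1\le t\le t_*,
$$
for all $T$ and $y$. We fix $a=\min\{\rho/2,\,1/(100C_*)\}$. Let $\alpha=\pm a$, and let $t_0$ be as in Corollary \ref{C:zero}. Then
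\begin{equation}\label{small}
\Big(\int\|(e^{\alpha N}-1)U_y^{t_0}\delta_0\|^2\,dy\Big)^{1/2}\le\frac{at_0}{100}+\frac a{100}\le\frac{at_0}{50}.
\end{equation}

We may assume that $\Lambda=[0,\ell)$. Put $X=X_{\alpha,\Lambda}$ and $Y=X_{0,\Lambda}$. Since $X_\alpha^{t_0}\delta_0=w^{t_0}e^{\alpha N}U_y^{t_0}\delta_0$, Lemma \ref{L:trace} and \eqref{small} give
$$
\lim_{\ell\to\infty}\ell^{-1/2}\|X^{t_0}-Y^{t_0}\|_2\le\frac{at_0}{50}.
$$
The matrix $Y$ is unitary, so $s_i(X^{t_0})\le1+s_i(X^{t_0}-Y^{t_0})$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{log0}
\sum_i\log^+s_i(X^{t_0})\le\sqrt\ell\,\|X^{t_0}-Y^{t_0}\|_2\le\ell\Big(\frac{at_0}{50}+o(1)\Big).
\end{equation}

For any matrix $A$ we have $\sum_i\log^+s_i(A)=\max_{0\le r\le\ell}\log\|\wedge^rA\|$. Hence this sum is subadditive with respect to products of matrices. Let us fix a multiple $t$ of $t_0$ such that $t^{-1}\log3\le a/100$. Then \eqref{log0} yields
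\begin{equation}\label{log1}
\sum_i\log^+s_i(X^t)\le\ell\Big(\frac{at}{50}+o(1)\Big).
\end{equation}

Now take $\eta$ from Lemma \ref{L:prod}. The matrix $\zeta^jX$ is $X_{\alpha,\Lambda}$ with $w$ replaced by $\zeta^jw$. By Corollary \ref{C:trace}, each of the $t$ terms on the left of \eqref{prod} equals $\ell(\Phi_\alpha(\eta)+o(1))$. Using \eqref{log1}, we conclude that
$$
\Phi_\alpha(\eta)\le\frac{\log3}{t}+\frac a{50}\le\frac{3a}{100}.
$$
By \eqref{adj} and the uniformity in Corollary \ref{C:trace}, we have $\|\adj(1-X)\|\le e^{a\ell/20}$ for all $y$ and $w$, when $\ell$ is large. Finally,
$$
\adj(1-X)(n,m)=e^{\alpha(n-m)}\adj(1-wU_{y,\Lambda})(n,m).
$$
Taking both signs of $\alpha$, we obtain \eqref{cof}.
\end{proof}

\section{Step III. Estimates for the Resolvent of a Box}

In this section $T$ satisfies \eqref{dioph}. Constants may depend on $V$ and $T$, but not on $y$ or $\Lambda$. We put
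$$
\beta=\frac1{2\nu+2},\qquad\theta=\frac\beta{\nu+4}.
$$

\subsection{Zeros of the Determinant}

\begin{lemma}\label{L:weyl}
For all $k\ge1$ we have $|\Tr U_{y,\Lambda}^k|\le Ck^{\nu+2}\ell^{1-\beta}$.
\end{lemma}
\begin{proof}
We may assume that $\Lambda=[0,\ell)$ and that $\ell$ is large. By Lemma \ref{L:bdry} with $\alpha=0$, we have $\|U_{y,\Lambda}^k-QU_y^k\|_1\le Ck$. Put $G_k(y)=U_y^k(0,0)$. By \eqref{cov},
\begin{equation}\label{trk}
\Tr U_{y,\Lambda}^k=\sum_{j=0}^{\ell-1}e^{-ik(Tj^2+yj)}G_k(y+2Tj)+O(k).
\end{equation}
Since $\partial_yU_y=-iNU_y$, formula \eqref{heis} gives $|G_k'|\le\sum_{s=1}^k\|NU_y^s\delta_0\|\le Ck^2$. Hence the sum of the moduli of the Fourier coefficients of $G_k$ is at most $Ck^2$. After expanding $G_k$ in \eqref{trk}, it remains to estimate the sums of $u_j=e^{-i(kTj^2+\xi j)}$, uniformly in $\xi\in\R$.

The inner sums in \eqref{vdc} are geometric. By \eqref{dioph}, they are bounded by $|\sin(khT)|^{-1}\le C(kH)^\nu$. Choosing $H=\lfloor\ell^{1/(\nu+1)}\rfloor$, we get $|\sum_ju_j|^2\le Ck^\nu\ell^{2-2\beta}$. The lemma follows.
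\end{proof}

\begin{lemma}\label{L:det}
Let $|z|=1$ and $\dist(z,\spec U_{y,\Lambda})\ge d$, where $0<d\le1$. Then, for large $\ell$,
\begin{equation}\label{det}
\log|\det(1-\bar zU_{y,\Lambda})|\ge-C\ell^{1-\theta}\log(4/d).
\end{equation}
\end{lemma}
\begin{proof}
Let $\zeta_1,\dots,\zeta_\ell$ be the eigenvalues of $\bar zU_{y,\Lambda}$. Then $|\zeta_i|=1$ and $|1-\zeta_i|\ge d$. Put $\varepsilon=\ell^{-\theta}$ and $r=1-\varepsilon$; for large $\ell$ we have $r\ge1/2$. By Lemma \ref{L:weyl},
$$
\sum_{k\ge1}r^k\Big|\sum_i\zeta_i^k\Big|\le C\varepsilon^{-\nu-3}\ell^{1-\beta}=C\varepsilon\ell .
$$
The Fourier series of the logarithm and of the Poisson kernel now give
\begin{equation}\label{two}
\sum_i\log|1-r\zeta_i|\ge-C\varepsilon\ell,\qquad
\sum_i\frac{1-r^2}{|1-r\zeta_i|^2}\le C\ell .
\end{equation}

Put $p_i=\varepsilon^2|1-r\zeta_i|^{-2}$. By \eqref{two}, $\sum_ip_i\le C\varepsilon\ell$. The identity $|1-r\zeta_i|^2=\varepsilon^2+r|1-\zeta_i|^2$ shows that
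$$
1-p_i=\frac{r|1-\zeta_i|^2}{|1-r\zeta_i|^2}\ge\frac{d^2}8 .
$$
We use the inequality $-\log(1-p)\le p\,\big(1-\log(1-p)\big)$, $0\le p<1$, which is equivalent to $(1+u)e^{-u}\le1$ for $u=-\log(1-p)$. It gives
$$
2\log|1-\zeta_i|\ge2\log|1-r\zeta_i|+\log(1-p_i)\ge2\log|1-r\zeta_i|-p_i\Big(1+\log\frac8{d^2}\Big).
$$
Summing over $i$ and using \eqref{two}, we arrive at \eqref{det}.
\end{proof}

\subsection{The Resolvent away from its Poles}

\begin{theorem}\label{T:res}
Let $\ell\ge\ell_1(V,T)$ and $|z|=1$. If $\dist(z,\spec U_{y,\Lambda})\ge\exp(-\ell^{\theta/2})$, then
\begin{equation}\label{res}
\big|(U_{y,\Lambda}-z)^{-1}(n,m)\big|\le e^{a\ell/10}\,e^{-a|n-m|},\qquad n,m\in\Lambda .
\end{equation}
\end{theorem}

\begin{corollary}\label{C:res}
Let $\ell\ge\ell_2(V,T)$ and $\exp(-\ell^{\theta/2})\le d\le1$. Put
$$
\Sigma(\Lambda,d)=\{z:\ |z|=1,\ \dist(z,\spec U_{y,\Lambda})\ge d\}.
$$
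If $n_0\in\Lambda$ and $\dist(n_0,\Z\setminus\Lambda)\ge\ell/4$, then
\begin{equation}\label{meas}
\|\1_{\Sigma(\Lambda,d)}(U_y)\,\delta_{n_0}\|\le e^{-a\ell/20}.
\end{equation}
\end{corollary}

\begin{proof}[Proof of the theorem]
By Lemma \ref{L:det}, $|\det(1-\bar zU_{y,\Lambda})|\ge e^{-a\ell/20}$ for large $\ell$. Combining this with \eqref{cof} for $w=\bar z$ and with Cramer's rule, we get \eqref{res}.
\end{proof}

\begin{proof}[Proof of the corollary]
Let $z\in\Sigma(\Lambda,d)$, and let $u=(U_{y,\Lambda}-z)^{-1}\delta_{n_0}$, extended by zero. Then $\|u\|\le d^{-1}$ and
\begin{equation}\label{quasi}
(U_y-z)u=\delta_{n_0}+u',\qquad u'=D_y\big(e^{-iV}-e^{-iQVQ}\big)u .
\end{equation}
The adjoint of \eqref{duh} with $A=-V$ shows that
$$
\|u'\|\le\sup_{0\le s\le1}\|(1-Q)Ve^{-isQVQ}u\| .
$$
Put $\phi(n)=a|n-n_0|$. Then $\phi\ge a\ell/4$ outside $\Lambda$, and $\|e^\phi u\|\le\sqrt\ell\,e^{a\ell/10}$ by \eqref{res}. Using \eqref{weight}, we obtain for large $\ell$
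$$
\|u'\|\le Ke^K\sqrt\ell\,e^{a\ell/10-a\ell/4}\le\varepsilon:=e^{-a\ell/8}.
$$
Let $I$ be the arc of the unit circle within distance $\varepsilon$ of $z$. By \eqref{quasi},
$$
\|\1_I(U_y)\delta_{n_0}\|\le\varepsilon\|u\|+\|u'\|\le2\varepsilon/d .
$$
The set $\Sigma(\Lambda,d)$ is covered by at most $C/\varepsilon$ such arcs with centres in $\Sigma(\Lambda,d)$. Therefore, the square of the left-hand side of \eqref{meas} is at most $C\varepsilon d^{-2}$. This is less than $e^{-a\ell/10}$ for large $\ell$.
\end{proof}

\section{Resonant and Nonresonant Sets}

Let $\tau$ denote the parameter which varies: $\tau=T$ in case (a), and $\tau=b$ in case (b). The other parameter is fixed. By periodicity, it is enough to consider $\tau\in[0,2\pi]$. For an integer $L\ge2$ we introduce the central box and two distant boxes,
$$
\Lambda_L^0=[-2L,2L],\qquad\Lambda_L^+=[3L,7L],\qquad\Lambda_L^-=[-7L,-3L].
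$$
Each of them has $\ell=4L+1$ points.

\begin{definition}
For an integer $q\ge1$, let $\OO(L,q)$ be the set of $\tau$ such that
$$
\dist\Big(\spec U_{b,\Lambda_L^0},\ \spec U_{b,\Lambda_L^+}\cup\spec U_{b,\Lambda_L^-}\Big)<2L^{-q}.
$$
The resonant set $\OO$ consists of those $\tau$ which, for every $q$, belong to infinitely many of the sets $\OO(L,q)$. Its complement is the nonresonant set.
\end{definition}

\begin{lemma}\label{L:geom}
The set $\OO(L,q)$ can be covered by $CL^4$ intervals of length $2\pi L^{-q}$, where $C$ is an absolute constant.
\end{lemma}

\begin{corollary}\label{C:geom}
The set $\OO$ has Hausdorff dimension zero.
\end{corollary}

\begin{proof}[Proof of the lemma]
The unitary matrices $U_{b,\Lambda}$ depend analytically on the real parameter $\tau$. Hence their eigenvalues $e^{-i\omega(\tau)}$ and normalized eigenvectors $\psi(\tau)$ can be chosen analytic \cite[Ch.~II]{Ka}. Since $\partial_TU_{b,\Lambda}=-iN^2U_{b,\Lambda}$ and $\partial_bU_{b,\Lambda}=-iNU_{b,\Lambda}$, we have
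$$
\partial_T\omega=\langle\psi,N^2\psi\rangle,\qquad\partial_b\omega=\langle\psi,N\psi\rangle .
$$
Let $\omega_0$ correspond to the central box, and $\omega_1$ to a distant one. In case (a), $\omega_0'\in[0,4L^2]$ and $\omega_1'\in[9L^2,49L^2]$. In case (b), $|\omega_0'|\le2L$ and $|\omega_1'|\in[3L,7L]$. In both cases $\omega_1-\omega_0$ is monotone, and
$$
L\le|\omega_1'-\omega_0'|\le49L^2 .
$$
If $|e^{-i\omega_1}-e^{-i\omega_0}|<2L^{-q}$, then $\dist(\omega_1-\omega_0,2\pi\Z)<\pi L^{-q}$. Such values of $\tau$ are covered by $CL^2$ intervals of length $2\pi L^{-q}$. There are $2(4L+1)^2$ pairs $(\omega_0,\omega_1)$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of the corollary]
The series $\sum_LL^4L^{-qs}$ converges for $s>5/q$. Hence the set of points lying in infinitely many $\OO(L,q)$ has dimension at most $5/q$. This holds for every $q$.
\end{proof}

The set of non-Diophantine $T$ also has dimension zero. Indeed, for every $\nu$, such a $T$ satisfies $|T/\pi-j/h|<h^{-\nu-1}$ for infinitely many pairs of integers $(j,h)$ with $h\ge1$. So this set has dimension at most $2/(\nu+1)$.

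\section{Proof of Localization}

By Section 6, the hypothesis of the next theorem holds outside a set of Hausdorff dimension zero, both in case (a) and in case (b).

\begin{theorem}\label{T:main}
Let $T$ be Diophantine and $\tau\notin\OO$. Then \eqref{main} holds with $\gamma=a/20$.
\end{theorem}

\begin{corollary}\label{C:pp}
The operator $U$ has an orthonormal basis of eigenfunctions $\psi_j$ such that $|\langle\delta_n,\psi_j\rangle|\le C_je^{-\gamma|n|}$.
\end{corollary}

\begin{corollary}\label{C:sob}
Estimate \eqref{sob} holds for every real $s$.
\end{corollary}

\begin{proof}[Proof of the theorem]
There is $q$ such that $\tau\notin\OO(L,q)$ for all large $L$. It is enough to consider large $|n|$, since the left-hand side of \eqref{main} never exceeds one. Put $L=\lfloor|n|/4\rfloor$ and $d=L^{-q}$. Then $|m|\le L$ and $4L\le|n|\le6L$. Let $\Lambda_L^\pm$ be the distant box which contains $n$. Corollary \ref{C:res} with $y=b$ applies to the point $m$ in $\Lambda_L^0$ and to the point $n$ in $\Lambda_L^\pm$.

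Since $\tau\notin\OO(L,q)$, the sets $\Sigma_0=\Sigma(\Lambda_L^0,d)$ and $\Sigma_1=\Sigma(\Lambda_L^\pm,d)$ cover the unit circle. We write $f=f\1_{\Sigma_0}+f(1-\1_{\Sigma_0})$. The second term vanishes outside $\Sigma_1$. By \eqref{meas},
$$
|\langle\delta_n,f(U)\delta_m\rangle|\le\|\1_{\Sigma_0}(U)\delta_m\|+\|\1_{\Sigma_1}(U)\delta_n\|\le2e^{-a\ell/20}.
$$
Here $\ell=4L+1\ge|n|-2$, and \eqref{main} follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:pp}]
Let $\psi$ be the projection of $\delta_m$ onto the continuous subspace of $U$. For every $t$ we have $U^t\psi=f_t(U)\delta_m$ with $|f_t|\le1$. By \eqref{main}, $|\langle\delta_n,U^t\psi\rangle|\le C_me^{-\gamma|n|}$ for all $n$ and $t$. Now consider the identity
$$
\|\psi\|^2=\sum_n|\langle\delta_n,U^t\psi\rangle|^2 .
$$
By Wiener's theorem, the Ces\`aro mean in $t$ of each term tends to zero. Dominated convergence gives $\psi=0$. Hence the spectrum is pure point.

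For an eigenvalue $z$, the vectors $\1_{\{z\}}(U)\delta_m$, $m\in\Z$, span a dense subspace of the eigenspace. By \eqref{main}, each of them is $O(e^{-\gamma|n|})$. The Gram--Schmidt process preserves this property.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:sob}]
Let $Q_0$ be the projection onto $|n|\le1$, and $Q_j$ the projection onto $2^{j-1}<|n|\le2^j$, $j\ge1$. The norm in $H^s$ is equivalent to $\big(\sum_j4^{js}\|Q_j\psi\|^2\big)^{1/2}$. If $j\ge j'+3$, then \eqref{main}, applied to $U^t$ and to $U^{-t}$, gives
$$
\|Q_jU^tQ_{j'}\|+\|Q_{j'}U^tQ_j\|\le C2^j\exp(-\gamma2^{j-1}).
$$
If $|j-j'|\le2$, we use $\|Q_jU^tQ_{j'}\|\le1$. Thus, the matrix $2^{(j-j')s}\|Q_jU^tQ_{j'}\|$ has row and column sums bounded uniformly in $t$. The Schur test gives \eqref{sob}.
\end{proof}

\section{Appendices}

\subsection{Appendix 1. Proof of Lemma \ref{L:vel}}

Let ${\cal A}$ be the linear space of uniformly bounded families $A_y$, strongly continuous in $y$, such that $S^{-1}A_yS=A_{y+2T}$. We give it the scalar product
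$$
(A,B)=\int\langle A_y\delta_0,B_y\delta_0\rangle\,dy .
$$
By \eqref{cov}, the map $({\cal U}A)_y=U_y^{-1}A_yU_y$ takes ${\cal A}$ into itself. Let us show that it is an isometry.

Suppose that a family $Z_y$ satisfies $|Z_y(n+j,m+j)|=|Z_{y+2Tj}(n,m)|$ for all $n$, $m$, $j$. Then
$$
\int\|Z_y\delta_0\|^2dy=\sum_n\int|Z_{y+2Tn}(0,-n)|^2dy=\int\|Z_y^*\delta_0\|^2dy .
$$
Both $Z_y=A_yU_y$ and $Z_y=A_y$ have this property. Therefore,
$$
({\cal U}A,{\cal U}A)=\int\|A_yU_y\delta_0\|^2dy=\int\|U_y^*A_y^*\delta_0\|^2dy=\int\|A_y^*\delta_0\|^2dy=(A,A).
$$

We have $J\in{\cal A}$ and $v_t=t^{-1}\sum_{s<t}{\cal U}^sJ$. By the mean ergodic theorem in the completion of ${\cal A}$, the sequence $v_t$ is Cauchy. This means that $v_te_0$ converges in ${\cal H}$. The operators $v_t$ commute with ${\cal S}$ and with bounded functions $h(y)$, so $v_t(he_n)$ converges for all $n$ and $h$. Such vectors span a dense subspace, and $\|v_t\|\le\|J\|$. Hence $v_t$ has a strong limit $v$, which is self-adjoint and has the stated commutation properties.

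The isometry ${\cal U}$ fixes the identity operator $I$. Hence $\langle e_0,v_te_0\rangle=(I,J)$. This number is the mean value of $-V'$, which is zero.

Finally, the vectors with finite support in $n$ form a core for each $N(t)/t=N/t+v_t$ and for $v$. On such vectors $N(t)/t\to v$. This implies strong resolvent convergence, and hence $f(N(t)/t)\to f(v)$ strongly for bounded continuous $f$ \cite[Theorems VIII.25 and VIII.20]{RS}. \qed

\subsection{Appendix 2. Proof of Lemma \ref{L:prod}}

Put $A_j=1-\zeta^jX$. Then $\prod_{j=0}^{t-1}A_j=1-X^t$ and $\|A_j\|\le K_1:=1+e^K$. Choose $\eta>0$ so that $(K_1+\eta)^t-K_1^t\le1$.

Let $A_j=O_j|A_j|$ be a polar decomposition with a unitary $O_j$. Then $|\det(A_j+\eta O_j)|=\DD_\eta(A_j)$, and
$$
\prod_{j=0}^{t-1}(A_j+\eta O_j)=1-X^t+E,\qquad\|E\|\le1 .
$$
Let $f_i$ be an orthonormal basis such that $\|X^tf_i\|=s_i(X^t)$. By Hadamard's inequality,
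$$
\prod_{j=0}^{t-1}\DD_\eta(A_j)=|\det(1-X^t+E)|\le\prod_i\|(1-X^t+E)f_i\|\le\prod_i\big(2+s_i(X^t)\big).
$$
It remains to note that $\log(2+s)\le\log3+\log^+s$. \qed

\section{List of the Main Notations}

\noindent
$U$, $N$ -- formula \eqref{U}; Diophantine $T$ and the exponent $\nu$ -- formula \eqref{dioph}

\noindent
$S$, $W$, $D_y$, $U_y$, $J$, $\rho$, $K$ -- beginning of Section 2

\noindent
$\Lambda$, $\ell$, $Q$, $U_{y,\Lambda}$, $X_\alpha$, $X_{\alpha,\Lambda}$ -- Section 2, before Lemma \ref{L:bdry}

\noindent
$\sigma$ -- formula \eqref{sigma}; $P$, $P_M$, $U_y^{(M)}$ -- Section 3.1

\noindent
${\cal H}$, ${\cal S}$, $e_n$, $v_t$, $v$, $N(t)$ -- Section 3.2; $t_0$, $t_*$ -- Corollary \ref{C:zero}

\noindent
$\DD_\eta$, $\Phi_\alpha$ -- Section 4.1; $a$ -- Theorem \ref{T:cof}

\noindent
$\beta$, $\theta$ -- beginning of Section 5; $\Sigma(\Lambda,d)$ -- Corollary \ref{C:res}

\noindent
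$\tau$, $\Lambda_L^0$, $\Lambda_L^\pm$, $\OO(L,q)$, $\OO$ -- Section 6

\end{document}
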